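\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calW}{\mathcal{W}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Largest disc covered by the planar simple random walk}
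\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the largest disc contained in the range of $n$ steps of the simple random walk on $\Z^2$. Its radius is known to be $n^{1/4+o(1)}$. We show that the exact order is $n^{1/4}(\log n)^{-1/8}$. We also show that the first time at which some disc of a given large radius is covered, divided by its mean, converges in law. The logarithmic factor is obtained by treating the square root of the occupation field like the norm of a branching Brownian motion of dimension zero.
\end{abstract}\section{Introduction}

Let $(S_n,n\ge0)$ be the simple random walk on $\Z^2$ started at the origin, and let $B(x,r)=\{y\in\Z^2:|y-x|<r\}$. A set is \textit{covered} once all of its points have been visited. We study the radius of the largest covered disc and its inverse,
\[
\rho_n^*=\sup\big\{\rho:\ \exists x\in\Z^2,\ B(x,\rho)\subset\{S_0,\dots,S_n\}\big\},\qquad \tau_\rho=\inf\{n:\rho^*_n\ge\rho\}.
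\]
R\'ev\'esz \cite{Rev90,Rev93} asked how large $\rho_n^*$ is, and bounded it between two powers of $n$. Dembo, Peres and Rosen \cite{DPR07} found the exponent: almost surely,
\begin{equation}\label{eq:dpr}
\log\rho_n^*=\frac14\log n+o(\log n).
\end{equation}
To our knowledge, the error term in \eqref{eq:dpr} has not been improved since.

The problem combines two extremal questions. The centre of the disc has to be a \emph{maximum} of the occupation measure at scale $\rho$, and the \emph{minimum} of the local time over the disc has to be positive. Each question has been studied on its own. The first order of the maximum was computed in \cite{DPRZ01}. For Brownian motion, Rosen \cite{Ros23} proved its tightness and Jego \cite{Jeg21} constructed the associated critical chaos. The minimum is the subject of the literature on cover times. The first order was found in \cite{DPRZ04} and the second in \cite{BeK17,Abe21}. Tightness for wired lattice domains is due to Louidor and Saglietti \cite{LoS24}, and limit laws were obtained recently in \cite{LoS26,Zho26,DRZ26}.

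These results on cover times concern a domain fixed in advance, under typical conditions. The largest covered disc is selected among $n^{1/2+o(1)}$ candidates, so it is covered on an event of polynomially small probability. We determine its radius up to a tight factor. We write $O_\P(1)$ for a tight family of random variables.

\begin{theorem}\label{thm:main}
We have
\[
\log\rho_n^*=\frac14\log n-\frac18\log\log n+O_\P(1).
\]
Moreover, there exist $C>0$ and a random variable $Z$ with values in $(0,+\infty)$ such that
\[
\frac{\rho^4(\log\rho)^{1/2}}{C}\le\E[\tau_\rho]\le C\rho^4(\log\rho)^{1/2}\qquad\text{for all }\rho\ge2,
\]
and
\begin{equation}\label{eq:main}
\lim_{\rho\to+\infty}\P\big(\tau_\rho>t\,\E[\tau_\rho]\big)=\E\big[e^{-t^2Z}\big]\qquad\text{for all }t>0.
\end{equation}
\end{theorem}

The letters $C$ and $c$ denote large and small positive constants whose values may vary, and $a\asymp b$ means $cb\le a\le Cb$. We write $x_+=x\vee0$ and $\log^kx=(\log x)^k$. Throughout, $\rho$ is large, and
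\[
\ell=\log\rho,\qquad h_r=2\log r-\tfrac12\log\log r .
\]

\begin{remark}
We do not prove that $\E[\tau_\rho]/(\rho^4(\log\rho)^{1/2})$ converges. The variable $Z$ is obtained as a limit in law of functionals of a planar Brownian path. We expect it to be a multiple of the mass of the critical chaos of \cite{Jeg21} at time $1$, but we do not prove this either.
\end{remark}

The exponent $1/8$ can be explained by analogy with a result of Mallein \cite{Mal15}. He showed that the logarithmic correction for the maximal norm of a branching Brownian motion in $\R^d$ is set by the product of two factors: $t^{-3/2}$ for staying below a frontier, and $t^{(d-1)/2}$ for the number of available directions. For a population growing like $e^{2t}$, this puts the maximum at
\[
2t-\frac34\log t+\frac{d-1}{4}\log t+O_\P(1).
\]
The second factor is also present in the density of a Bessel process with respect to Brownian motion, as used in \cite{KLZ23}. In this form it makes sense for $d=0$.

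Run the walk for $N^2$ steps. Suitably normalised, the square roots of its local times on circles of radius $Ne^{-t}$ behave like $e^{2t}$ branching Bessel processes of dimension $0$. Their maximum is therefore close to $2t-\log t$. By \cite{LoS24}, a disc of radius $\rho$ gets covered when this quantity is close to $h_\rho$. With $t=\log(N/\rho)$, the balance reads
\[
2\log(N/\rho)-\log\log(N/\rho)=2\log\rho-\tfrac12\log\log\rho+O(1),\qquad\text{that is,}\qquad N\asymp\rho^2\ell^{1/4}.
\]

To make this rigorous we use a frontier and truncated moment method, as does \cite{Mal15}. We apply it to numbers of annulus crossings, as in \cite{DPRZ01,DPR07,BeK17}, embedded in a Bessel process as in \cite{BRZ19}. The limit law is reached by conditioning on the coarse scales, as in \cite{BDZ16}. Crossing numbers are not precise enough near the scale $\rho$, where the maximum and the minimum interact. There we use a coupling (Lemma~\ref{lem:coupling}) in which squares are covered when a Gaussian free field exceeds independent thresholds.

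Section~\ref{sec:prelim} gathers the results we quote, together with a ballot estimate and a Gaussian comparison. Section~\ref{sec:cover} estimates the probability that a cloud of excursions covers a disc. Section~\ref{sec:upper} bounds $\rho_n^*$ from above with a frontier. Section~\ref{sec:lower} contains the second moment computation and the Poisson approximation, and ends with the proof of Theorem~\ref{thm:main}.

\section{Preliminary lemmas}\label{sec:prelim}

\subsection{Random walk excursions}

For an integer $r$, let $Q(x,r)=\{y\in\Z^2:|y-x|_\infty<r\}$. For a finite set $D\subset\Z^2$, let $G_D(x,y)$ be $\pi/2$ times the mean number of visits to $y$ before leaving $D$, starting from $x$. We use the following classical estimates \cite[Chapters 4 and 6]{LaL10}.

If $D$ has diameter $R$, then $G_D(x,y)\le\log\frac{R}{1\vee|x-y|}+C$. The matching lower bound holds in the bulk of a disc or a square. We have $G_{B(0,R)}(0,y)=\log(R/|y|)+O(1/|y|)$, and
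\begin{align}
\P_y\big(\text{hit }B(0,r)\text{ before leaving }B(0,R)\big)&=\frac{\log(R/|y|)+O(1/r)}{\log(R/r)},&& r\le|y|\le R,\label{eq:annulus}\\
\P_y\big(\text{leave }B(0,R)\text{ at }b\big)&=\big(1+O(\tfrac{|y|}R)\big)\P_0\big(\text{leave }B(0,R)\text{ at }b\big),&&|y|\le R/2,\label{eq:exit}\\
\P_y\big(\text{enter }B(0,r)\text{ at }b\big)&=\big(1+O(\tfrac r{|y|}\log\tfrac{|y|}r)\big)\mathrm{hm}_r(b),&&|y|\ge2r,\label{eq:entrance}
\end{align}
where $\mathrm{hm}_r$ is the harmonic measure of $B(0,r)$ from infinity.

An \emph{excursion} in $D$ is a path $(\gamma_0,\dots,\gamma_k)$, $k\ge2$, with both ends in the outer boundary $\partial D$ and all other points in $D$. Let $\nu_D$ give it mass $(2\pi)^{-1}4^{1-k}$. Then $\nu_D(x\in\gamma)=1/G_D(x,x)$. For $U:\partial D\to\R_+$, let $\calE^{D,U}$ be a Poisson process of excursions with intensity $\frac12U(\gamma_0)U(\gamma_k)\nu_D(\gamma)$.

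When $U$ is a constant $h$, these are the excursions of the walk with edge rates $1/(2\pi)$ and wired boundary, run until its local time at the boundary is $h^2/2$. This couples the processes $\calE^{D,h}$ increasingly in $h$. Our only input on cover times is the following.

\begin{theorem}[{\cite[Theorem 2.1]{LoS24}}]\label{thm:LS}
The smallest $h$ such that $\calE^{Q(0,R),h}$ covers $Q(0,R)$ is $h_R+O_\P(1)$.
\end{theorem}

The \emph{cable graph} of $D$ is the union of the edges with an endpoint in $D$, seen as segments. The \emph{free field} $\phi$ in $D$ is the centred Gaussian field with covariance $G_D$. It is extended to a continuous function on the cable graph by independent Brownian bridges. The excursions of $\calE^{D,U}$ are the traces on $\Z^2$ of a Poisson process of Brownian excursions on the cable graph, whose occupation field we denote by $L_{\calE}$.

\begin{theorem}[{\cite{Lup16}, \cite[Section 2]{ALS20}}]\label{thm:iso}
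Let $L_\calL$ be the occupation field of an independent Poisson loop soup $\calL$ of intensity $1/2$ on the cable graph of $D$. Then $L_\calE+L_\calL$ has the law of $\frac12(\phi+\bar U)^2$, where $\bar U$ is the harmonic extension of $U$.
\end{theorem}

We also recall that for $x\in Q\subset D$, the number of loops that visit both $x$ and $\partial Q$ has mean $\frac12\log(G_D(x,x)/G_Q(x,x))$.

\subsection{Bessel process and ballot estimates}

Let $X$ be a Bessel process of dimension $0$ \cite[Chapter XI]{ReY99}. Its transition over $[t,t+\Delta]$ can be sampled in two steps. First draw a Poisson variable $T$ with mean $X_t^2/(2\Delta)$, which we call the \emph{count} of the interval. Then $X_{t+\Delta}$ is $\Delta^{1/2}$ times the norm of a standard Gaussian vector in $\R^{2T}$. With $Y=\sqrt{2\Delta T}$, Gaussian concentration gives
\begin{equation}\label{eq:chi}
\E\big[e^{\lambda X_{t+\Delta}}\,\big|\,T\big]\le e^{\lambda Y+\lambda^2\Delta/2},\qquad\lambda\ge0.
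\end{equation}
Given $T$, the count of the next interval, of length $\Delta'$, is a sum of $T$ independent variables with law $((1-q)q^n,n\ge0)$, where $q=\Delta/(\Delta+\Delta')$.

Given $X$, the counts of disjoint intervals are independent. If $w=X_tX_{t+\Delta}/(2\Delta)>0$ and $\pi_w$ is the Poisson law of mean $w$, then $\P(T=n\,|\,X)$ is proportional to $\pi_w(n)\pi_w(n-1)$, hence at most $C\pi_w(n-1)$. Therefore
\begin{equation}\label{eq:count}
\P\Big(\big|Y-\sqrt{X_tX_{t+\Delta}}\big|\ge z\,\Big|\,X\Big)\le Ce^{-cz^2/\Delta}.
\end{equation}

On paths that stay positive during $[a,L]$, the Bessel process of dimension $d$ has density
\[
(X_L/X_a)^{(d-1)/2}\exp\Big(-\frac{(d-1)(d-3)}8\int_a^LX_t^{-2}dt\Big)
\]
with respect to Brownian motion. We take $d=0$ and apply Girsanov's theorem. If $X_t=2t-b_t$ with $b$ a Brownian motion under $\Q$, then
\begin{equation}\label{eq:girsanov}
\E\big[F(X);X_L>0\big]=\Q\Big[F(X)\,\chi\,\Big(\frac{X_a}{X_L}\Big)^{1/2}e^{-2(L-a)+2(b_L-b_a)}\Big],\qquad \chi=\ind{X>0}\,e^{-\frac38\int_a^LX_t^{-2}dt}.
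\end{equation}

We set $f(t)=3\log^2t$.

\begin{lemma}\label{lem:ballot}
Let $3\le a\le L/4$ and $|y|\le\sqrt L$, and let $b$ be a Brownian bridge from $v$ at time $a$ to $y$ at time $L$. Let $\zeta$ be the last time at which $b_t\le f(t)$, with $\zeta=a$ if there is none. For $a\le a'\le L/2$,
\[
\P\big(b\ge-f\text{ on }[a,L],\ \zeta\ge a'\big)\le C(a+|v|)^3\,\frac{y_+(a')^{-1/3}+\log^5L}{L}.
\]
\end{lemma}

\begin{proof}
We may assume $y\ge-f(L)$, so it is enough to prove the bound with $|y|$ in place of $y_+$. A bridge of length $t$ from $\alpha$ to $\beta$ stays positive with probability $1-e^{-2\alpha_+\beta_+/t}$. On $\{b\ge-f\}$ we have $b\ge-f(\zeta)$ on the whole of $[a,L]$. The part $\zeta\le2a$ of the event thus has probability at most $C(|v|+f(2a))(|y|+f(2a))/L$.

Let $2a\le t\le L/2$ and $H=f(2t)$. If $\zeta\in[t,2t]$, then $\min_{[a,t]}b\ge-H$ and $\min_{[t,L]}b\in[-H,H]$. Given $b_t$, these two events are independent, with probabilities at most
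\[
C(|v|+H)(|b_t|+H)/t\qquad\text{and}\qquad CH(|b_t|+|y|+H)/L .
\]
As $\E[b_t^2]\le C(v^2+t)$, the product has mean at most $C(1+|v|)^3H^2(1+|y|t^{-1/2})/L$. We sum over dyadic values of $t$, the last one being $L/2$.
\end{proof}

\subsection{Gaussian estimates}

We call a centred Gaussian field $\eta$ on $\{1,\dots,K\}^2$ \emph{log-correlated} if $\Cov(\eta_i,\eta_{i'})=\log\frac{K}{1\vee|i-i'|}+O(1)$. Let $\eta^*=\max\eta-2\log K+\frac34\log\log K$. By \cite[Proposition 1.1 and Section 2]{DRZ17},
\begin{equation}\label{eq:drz}
\P(\eta^*\ge z)\le Cze^{-2z-cz^2/\log K}\ \ (z\ge1),\qquad \P(\eta^*\ge z)\ge cze^{-2z}\ \ (1\le z\le\sqrt{\log K}).
\end{equation}
The next lemma is a variant of the inequalities of Kahane \cite{Kah85} and Gordon \cite{Gor85}.

\begin{lemma}\label{lem:comparison}
Let $A=(A_{i,v})$ and $A'=(A'_{i,v})$ be finite centred Gaussian vectors such that
\[
\E(A_{i,v}-A_{i',v'})^2\le\E(A'_{i,v}-A'_{i',v'})^2,
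\]
with equality when $i=i'$. Let $c_i>0$, and let $F(z)$ be either $\max_ic_i\max_ve^{z_{i,v}}$ or $\max_ic_i\min_ve^{z_{i,v}}$. Then, with variances taken coordinatewise,
\[
\E F\big(A-\tfrac12\Var A\big)\le\E F\big(A'-\tfrac12\Var A'\big).
\]
\end{lemma}

\begin{proof}
We replace $F$ by $(\sum_iF_i^\beta)^{1/\beta}$, where $F_i=c_i(\sum_ve^{\pm\beta z_{i,v}})^{\pm1/\beta}$, and let $\beta\to+\infty$ at the end. Write $\alpha,\alpha'$ for pairs $(i,v)$. Adding $t$ to all coordinates multiplies $F$ by $e^t$, so $\sum_{\alpha'}\partial_{\alpha\alpha'}F=\partial_\alpha F$. Moreover $\partial_{\alpha\alpha'}F\le0$ when the first indices of $\alpha$ and $\alpha'$ differ.

Take $A,A'$ independent and $A^t=\sqrt{1-t}A+\sqrt tA'$. Gaussian integration by parts gives
\[
\frac d{dt}\E F\big(A^t-\tfrac12\Var A^t\big)=-\frac14\sum_{\alpha,\alpha'}\big(\E(A'_\alpha-A'_{\alpha'})^2-\E(A_\alpha-A_{\alpha'})^2\big)\E[\partial_{\alpha\alpha'}F]\ge0.\qedhere
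\]
\end{proof}

\section{Covering a disc with excursions}\label{sec:cover}

Let $M=\log^{30}\ell$. Consider a set $D$ of diameter at most $\rho e^M$, an integer $r\ge\rho e^{-M}$, and disjoint, non-adjacent squares $Q(x_i,5r)\subset D$. Given a free field $\phi$ in $D$, let $H_i$ be the harmonic extension to $Q_i=Q(x_i,4r)$ of its values on $\partial Q_i$. We set
\[
g_i=H_i(x_i),\qquad\omega_i=C_1\max_{Q(x_i,3r)}|H_i-g_i|,
\]
where the constant $C_1$ is fixed below.

The covariance of $H_i(v)$ and $H_{i'}(v')$ is $G_D(v,v')-\ind{i=i'}G_{Q_i}(v,v')$. Also, $\Var(H_i(v)-H_i(v'))\le C|v-v'|/r$ on $Q(x_i,3r)$. By the inequalities of Dudley and Borell,
\begin{equation}\label{eq:osc}
\P(\omega_i\ge z)\le Ce^{-cz^2}.
\end{equation}

Let $\Xi_r$ be the smallest $h$ such that $\calE^{Q(0,4r),h}$ covers $Q(0,r)$. The following coupling rests on a Markov property of loop soups, in the spirit of \cite{Wer16}.

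\begin{lemma}\label{lem:coupling}
Let $h\ge1.9\,\ell$, and let $\calC$ be the set of $i$ such that $\calE^{D,h}$ covers $Q(x_i,r)$. On the same probability space one can construct a free field $\phi$ in $D$, a $\phi$-measurable set $\calB$ of indices, i.i.d.\ copies $\Xi^{(i)}$ of $\Xi_r$ independent of $\phi$, and a set $\calC^+\supset\calC$, such that for all $i\notin\calB$,
\begin{equation}\label{eq:sandwich}
\Xi^{(i)}\le h+g_i-\omega_i\quad\Longrightarrow\quad i\in\calC^+\quad\Longrightarrow\quad\Xi^{(i)}\le h+g_i+\omega_i .
\end{equation}
Moreover, for all $i$, all $k\ge1$ and all $a\in\R$,
\begin{gather}
\P(\#\calB\ge k)\le\rho^{-k/2}+e^{-\ell^{3/2}},\qquad \P(i\notin\calC)\le2\P(i\notin\calC^+),\label{eq:bad}\\
\P(i\in\calC^+\setminus\calC,\ g_i\ge a)\le\ell^{-1/2}\P(g_i\ge a-C)+e^{-\sqrt\ell}.\label{eq:loops}
\end{gather}
\end{lemma}

\begin{proof}
We add an independent loop soup $\calL$ to $\calE=\calE^{D,h}$ and set $U=\sqrt{2(L_\calE+L_\calL)}$. It has the law of $|h+\phi|$. Let $\Gamma_i$ be the cycle of cables at sup-distance $4r$ from $x_i$, and $\Gamma=\bigcup\Gamma_i$. Let $L^+$ be the occupation field of $\calE$ and of the loops that meet $\Gamma$. We define $\calC^+$ as the set of $i$ such that $L^+>0$ on $Q(x_i,r)$.

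We first identify the law of $L^+$ given $U|_\Gamma$. Given $\phi|_\Gamma$, the restrictions of $\phi$ to the $Q_i$ are independent free fields with the given boundary values. If $|h+\phi|$ does not vanish on $\Gamma_i$, then $h+\phi$ has constant sign there. By Theorem~\ref{thm:iso} in $Q_i$, the field $\frac12(h+\phi)^2$ is then distributed in $Q_i$ as the occupation field of $\calE^{Q_i,|h+\phi|}$ plus that of an independent loop soup in $Q_i$. This law depends on $\phi|_\Gamma$ only through $|h+\phi|$.

On the other hand, $\frac12U^2-L^+$ is, in each $Q_i$, the occupation field of a loop soup in $Q_i$. These soups are independent of one another and of $(L^+,U|_\Gamma)$. We may thus divide conditional Laplace transforms. Given $U|_\Gamma$, the fields $L^+|_{Q_i}$, over the $i$ with $U>0$ on $\Gamma_i$, are independent and distributed as the occupation fields of $\calE^{Q_i,U}$.

We now sample $\phi$ from its conditional law given $|h+\phi|=U$ on $\Gamma$, using fresh randomness, and set
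\[
\calB=\big\{i:\min\nolimits_{\Gamma_i}(h+\phi)<\ell/20\big\}.
\]

Let $i\notin\calB$. Of each excursion in $Q_i$ that meets $Q(x_i,r)$, keep the piece between its first visit $v$ and its last visit $v'$ to that square. Let $\nu'$ be the image of $\nu_{Q_i}$ under this map. By reversibility, the pieces of $\calE^{Q_i,U}$ have intensity $\frac12\tilde U(v)\tilde U(v')\nu'$. Here $\tilde U(v)$ is the mean of $U$ at the exit point from $Q_i$ of a walk started at $v$ and conditioned not to return to $Q(x_i,r)$.

For $y\in\partial Q(x_i,2r)$, stopping the martingale $H_i(S)-g_i$ gives
\[
\Big|\E_y\big[\phi(\text{exit point from }Q_i)-g_i;\ Q(x_i,r)\text{ is not hit before}\big]\Big|\le2\max_{Q(x_i,3r)}|H_i-g_i| .
\]
The event in this expectation has probability at least $c$. Hence $|\tilde U-h-g_i|\le\omega_i$ if $C_1$ is large enough.

Take a Poisson process of pairs (piece, $t$) with intensity $\nu'\otimes dt$. We realise the pieces of $\calE^{Q_i,U}$ as its points with $t\le\frac12\tilde U(v)\tilde U(v')$. We define $\Xi^{(i)}$ as the smallest $h'$ such that the pieces with $t\le h'^2/2$ cover $Q(x_i,r)$. For $i\in\calB$ we draw $\Xi^{(i)}$ independently. Then \eqref{eq:sandwich} holds, and given $\phi$ the $\Xi^{(i)}$ are i.i.d.\ with the law of $\Xi_r$.

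To bound $\#\calB$, decompose $\phi$ in the squares $Q(x_i,5r)$ into harmonic parts and independent free fields. The harmonic parts have variance at most $CM$ on $\Gamma$, so they exceed $-\ell/20$ there with probability at least $1-e^{-\ell^{3/2}}$. The free fields have variance at most $(1+o(1))\ell$. Each of them goes below $-1.8\,\ell$ on a given cable with probability at most $\rho^{-1.62+o(1)}$. As $\Gamma$ has $\rho^{1+o(1)}$ cables, independence gives the first part of \eqref{eq:bad}.

If $i\notin\calC$, pick a vertex of $Q(x_i,r)$ not visited by $\calE$. For $i$ to belong to $\calC^+$, some loop must visit both this vertex and $\partial Q_i$. Thus
\begin{equation}\label{eq:oneloop}
\P(i\in\calC^+\setminus\calC\,|\,\calE)\le CM/\ell\le\ell^{-1/2},
\end{equation}
which gives the second part of \eqref{eq:bad}.

Finally, let $\langle\cdot\rangle$ denote the average with respect to the exit law from $Q_i$ started at $x_i$. The variable $\hat g_i=\langle\sqrt{2L_\calE}\rangle-h$ is a function of $\calE$. For $i\notin\calB$ we have $0\le g_i-\hat g_i\le40\langle L_\calL\rangle/\ell$.

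Now $2\langle L_\calL\rangle$ has the law of $\langle\phi^2\rangle$. This Gaussian quadratic form has mean at most $2\ell$, and its largest eigenvalue is at most $\max_{v\in\partial Q_i}\langle G_D(v,\cdot)\rangle=\max_{v\in\partial Q_i}G_D(v,x_i)\le CM$. It is therefore smaller than $8\ell$ with probability at least $1-e^{-c\ell/M}$. So $g_i-C\le\hat g_i\le g_i$ with probability at least $1-\frac12e^{-\sqrt\ell}$, and \eqref{eq:loops} follows from \eqref{eq:oneloop}.
\end{proof}

With this coupling, tightness improves to tail estimates. The use of many small squares in (iii) is borrowed from \cite{CGPV13}.

\begin{lemma}\label{lem:tails}
Let $r$ be a large integer, and take $\rho=r$.
\begin{enumerate}
\item[(i)] For all $z\in\R$, $\P(\Xi_r>h_r+z)\le C(e^{-z}+\ell^{-20})$.
\item[(ii)] We have $\P(\Xi_r>h_r-C)\ge c$.
\item[(iii)] If $D\supset Q(x,4r)$ has diameter $re^{m_D}$ with $m_D\le M$, then for $0\le y\le h_r$,
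\[
\P\big(\calE^{D,h_r-y}\text{ covers }Q(x,r)\big)\le Ce^{-cy^2/m_D}+Ce^{-\ell^{3/2}}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $K\in[10,\ell^{10}]$ be an integer, and place $cK^2$ squares in $D=Q(0,Kr)$. By Theorem~\ref{thm:LS}, $\calE^{D,h}$ covers $D$ with probability at least $0.9$ for $h=h_r+2\log K+C$. So with probability at least $0.8$ we have $\Xi^{(i)}\le h+g_i+\omega_i$ for all $i$.

By symmetry and \eqref{eq:osc}, $\P(g_i+\omega_i\le C)\ge0.49$. Hence, with probability at least $0.3$, a quarter of the indices satisfy $g_i+\omega_i\le C$. Independence then gives $\P(\Xi_r\le h+C)^{cK^2}\ge0.1$. Thus $\P(\Xi_r>h_r+2\log K+C)\le CK^{-2}$, which is (i).

(ii) Let $D=Q(0,R)$ with $R\asymp r$, and $h=h_R-C_0$. We choose $C_0$ so that $\calE^{D,h}$ fails to cover $D$ with probability at least $0.9$. We have to show that this failure is not due to the boundary.

A vertex $x$ is uncovered with probability $e^{-h^2/(2G_D(x,x))}\le C\ell R^{-2}$. So with probability $1-o(1)$, all vertices within $R\ell^{-2}$ of $\partial D$ are covered.

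For $d\ge R\ell^{-2}/2$, the vertices at distance between $d$ and $2d$ from $\partial D$ lie in $CR/d$ squares of radius $r'=\lfloor d/10\rfloor$. We apply Lemma~\ref{lem:coupling} to each of them separately. Here $\Var g_i\le C$. By (i) and \eqref{eq:osc}, such a square is uncovered with probability at most
\[
2\P(\Xi^{(i)}>h+g_i-\omega_i)+2\P(\calB\ne\emptyset)\le C\big(e^{h_{r'}-h}+\ell^{-20}\big)\le C(d/R)^2 .
\]
Summing over dyadic $d\le\delta R$, we see that the probability of an uncovered vertex within $\delta R$ of $\partial D$ is at most $C\delta+o(1)$.

Fix $\delta$ small, and take $R$ with $\lfloor\delta R/10\rfloor=r$. The rest of $D$ lies in a bounded number of squares of radius $r$, so one of them is uncovered with probability at least $c$. For this square, $\P(\Xi^{(i)}>h+g_i-\omega_i)\ge c$. Since $g_i$ and $\omega_i$ are tight, (ii) follows.

(iii) We may assume $y\ge C\sqrt{m_D}$ and, by monotonicity, $y\le\ell/20$. Let $k=\lceil y\rceil$. Place $k^2$ squares of radius $r'=\lfloor r/(10k)\rfloor$ in $Q(x,r)$, on a grid of mesh $11r'$.

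The variable $\Sigma=k^{-2}\sum_i(|g_i|+\omega_i)$ has mean at most $C(m_D+\log k)^{1/2}\le y/8$. It is a maximum of centred Gaussian variables with variance at most
\[
Ck^{-4}\sum_{i,i'}\Big(m_D+\log\frac{3r}{r'\vee|x_i-x_{i'}|}\Big)\le Cm_D .
\]
By Borell's inequality, $\P(\Sigma>y/4)\le e^{-cy^2/m_D}$.

Suppose that $\Sigma\le y/4$ and $\#\calB<k^2/4$. Then at least $k^2/4$ indices $i\notin\calB$ satisfy $g_i+\omega_i\le y/2$. If $Q(x,r)$ is covered, all of them satisfy $\Xi^{(i)}\le h_r-y/2\le h_{r'}-C$. By (ii), this has probability at most $e^{-ck^2}$ given $\phi$. We conclude with \eqref{eq:bad}.
\end{proof}

We now fix the intermediate scales
\[
s=\lceil\rho\exp(\log^{20}\ell)\rceil,\quad R=s\ell^{12},\quad R'=s\ell^{42},\quad m=\log(R/\rho),\quad m'=\log(R'/\rho),\quad\theta=s^2/R^2 .
\]
The \emph{cell} of $x\in s\Z^2$ is $x+[-s/2,s/2)^2$. It is \emph{good} if it contains a point $y\in\Z^2$ such that $B(y,\rho)$ is covered. We define two probabilities:
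\begin{itemize}
\item $p(z)$ is the probability that the cell of $0$ is good for $\calE^{B(0,R),\,h_\rho-2m-z}$;
\item $p'(z)$ is the probability that the cell of $0$ and the cell of some $x\ne0$ with $|x|\le3s\ell^{24}$ are both good for $\calE^{B(0,R'),\,h_\rho-2m'-z}$.
\end{itemize}
Both are set to $0$ when the level of the excursion process is negative. We let
\[
\mu_\rho(dz)=\theta^{-1}\sqrt m\,e^{2z}p(z)\,dz,\qquad\kappa_\rho=\frac1{\sqrt{\pi m}}\int z_+\,\mu_\rho(dz).
\]

\begin{lemma}\label{lem:window}
We have $\int e^{|z|/\sqrt m}\mu_\rho(dz)\le C$ and $c\le\kappa_\rho\le C$. Moreover, for all $z\in\R$,
\begin{equation}\label{eq:twocells}
p'(z)\le e^{-\log^{5/4}\ell}\big(e^{-2z}+e^{\log^2\ell-4z}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $r$ be $\lfloor\rho/20\rfloor$ or $\lceil\rho\rceil$, and $D=B(0,R)$. Let $(x_i)$ be the $K\times K$ points of $11r\Z^2$ in a centred square of side $2s$ in the first case, and $s/2$ in the second. Then $K^2\asymp\theta e^{2m}$. We set $\xi_i=(\Xi^{(i)}-h_\rho)\vee(-\ell^{3/4})$. By Lemma~\ref{lem:tails}, the $\xi_i$ are tight and $\P(\xi_i\le-y)\le Ce^{-cy^2}$. The truncation affects none of them, except with probability $e^{-c\ell^{3/2}}$. Let
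\[
V^+=\max_i(g_i+\omega_i-\xi_i)-2m,\qquad V^-=\max_i\big(g_i-\omega_i-(\xi_i)_+\big)-2m .
\]
We claim that for fixed $a\in\R$, $\lambda=2+a/\sqrt m$ and $\rho$ large enough,
\begin{equation}\label{eq:moments}
\E e^{\lambda V^-}\le\E e^{\lambda V^+}\le C(a)\,\theta m^{-1/2},\qquad\text{and}\qquad\E e^{\lambda V^-}\ge ce^{ca}\theta m^{-1/2}\ \text{ if }a\ge0 .
\end{equation}

The variables $g_i\pm\omega_i$ are the maximum and the minimum of the family $g_i\pm C_1(H_i(v)-g_i)$, $v\in Q(x_i,3r)$. The covariances of these families are $\log\frac R{r\vee|x_i-x_{i'}|}+O(1)$. Conditionally on $(\xi_i)$, we compare them by Lemma~\ref{lem:comparison} with
\[
\eta_i\pm C_1(H_i'(v)-g_i'),
\]
where $\eta$ is log-correlated and the $H_i'$ are copies of the $H_i$, independent of each other and of $\eta$.

For the upper bound, we include in $\eta$ i.i.d.\ Gaussian variables of large constant variance, so that the increments of the second family dominate. This gives
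\[
\E e^{\lambda V^+}\le Ce^{(\lambda^2/2-2\lambda)(m-\log K)}\,\E\exp\Big(\lambda\max_i(\eta_i+\omega_i'-\xi_i)-2\lambda\log K\Big).
\]
The prefactor is of order $\theta$, since $m-\log K=O(\log\ell)$. The independent variables $\omega_i'-\xi_i$ are stochastically dominated by $C+C(n_i)_+$, with $n_i$ standard Gaussian. Both $\eta$ and $\eta+Cn$ are log-correlated. By \eqref{eq:drz}, the last expectation is at most
\[
Cm^{-3/2}\Big(1+\int_0^{+\infty}ze^{az/\sqrt m-cz^2/m}dz\Big)\le C(a)m^{-1/2}.
\]

For the lower bound, we keep only a sublattice of large constant index. The increments of the first family then dominate those of the second, with $\eta$ log-correlated on the smaller grid. We evaluate the maximum at the point where $\eta$ is largest. Tightness of $\omega_i'+(\xi_i)_+$ and \eqref{eq:drz} give $\E e^{\lambda V^-}\ge c\theta m^{-3/2}\int_1^{\sqrt m/2}ze^{az/\sqrt m}dz$. This proves \eqref{eq:moments}.

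Take $r=\lfloor\rho/20\rfloor$. Every disc of radius $\rho$ centred in the cell contains one of the squares $Q(x_i,r)$. By Lemma~\ref{lem:coupling}, $p(z)\le\P(V^+\ge z)+\rho^{-1/3}$ for $|z|\le\ell^{1/5}$. For $z>\ell^{1/5}$, Lemma~\ref{lem:tails}(iii) and a union bound give $p(z)\le e^{-5z}$, and likewise $p'(z)\le e^{-5z}$. For $z<-\ell^{1/5}$ we use $p\le1$. With \eqref{eq:moments} for $a=\pm1$, we obtain $\int e^{|z|/\sqrt m}\mu_\rho(dz)\le C$, hence $\kappa_\rho\le C$.

Take now $r=\lceil\rho\rceil$, so that $Q(x_i,r)\supset B(x_i,\rho)$. We have $\P(g_i\ge2m+z-C)\le Ce^{-2m-2z}$. So \eqref{eq:sandwich} and \eqref{eq:loops} give
\begin{equation}\label{eq:plower}
p(z)\ge\P(V^-\ge z)-C\ell^{-1/2}\theta e^{-2z},\qquad0\le z\le m .
\end{equation}
Let $\mu^-(dz)=\theta^{-1}\sqrt m\,e^{2z}\P(V^-\ge z)dz$. By \eqref{eq:moments} its mass is bounded, and we can fix $a$ so large that
\[
\int_{z\ge\sqrt m/a}e^{az/\sqrt m}\mu^-(dz)\ge ce^{ca}-e\,\mu^-(\R)\ge1 .
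\]
The Cauchy--Schwarz inequality and \eqref{eq:moments} for $2a$ give $\mu^-([\sqrt m/a,+\infty))\ge c$, while $\mu^-([m,+\infty))\to0$. By \eqref{eq:plower}, $\mu_\rho([\sqrt m/a,m])\ge c$, hence $\kappa_\rho\ge c$.

It remains to prove \eqref{eq:twocells} for $|z|\le\ell^{1/5}$. We take $D=B(0,R')$, $r=\lfloor\rho/20\rfloor$, and the points $x_i\in11r\Z^2$ with $|x_i|\le4s\ell^{24}$. Let $d=s\exp(-\log^{3/2}\ell)$. On the event defining $p'(z)$, either a square within distance $2d$ of the boundary of the central cell is covered, or two squares at distance at least $d$ are covered.

Tilting the law of $\phi$ by $e^{2g_i}$ or $e^{2g_i+2g_{i'}}$ shifts $\omega_i$ and $\omega_{i'}$ by $O(1)$. So, for $|x_i-x_{i'}|\ge d$,
\[
\E e^{2(g_i+\omega_i-\xi_i)}\le Ce^{2m'},\qquad\E e^{2(g_i+\omega_i-\xi_i)+2(g_{i'}+\omega_{i'}-\xi_{i'})}\le Ce^{4m'}(R'/d)^4 .
\]
There are at most $Ce^{2m'}$ squares, of which at most $C(d/s)e^{2m'}$ are near the boundary of the cell. Markov's inequality and Lemma~\ref{lem:coupling} give
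\[
p'(z)\le C(d/s)e^{-2z}+C(R'/d)^4e^{-4z}+\rho^{-1/3},
\]
which implies \eqref{eq:twocells}.
\end{proof}

\section{The upper bound on the covered radius}\label{sec:upper}

We fix $u_0>1$. For $u\in[1/u_0,u_0]$ we set
\[
N=u\rho^2\ell^{1/4},\qquad\varepsilon=s^2/N^2 .
\]
Limits as $\rho\to+\infty$ are uniform in $u$. The constants $C,c$ do not depend on $u_0$ once $\rho$ is large enough. We write $\delta_j$ for any sequence tending to $0$.

Let $I$ be the largest integer such that $N((I-6)!)^{-6}\ge s\ell^{48}$. We use the radii
\[
r_i=N(i!)^{-6}\quad(i\le I-6),\qquad r_i=s\ell^{6(I+2-i)}\quad(I-5\le i\le I+2),
\]
so that $r_{I-5}=R'$, $r_I=R$ and $r_{I+2}=s$. We set $t_i=\log(N/r_i)$, $\Delta_i=t_{i+1}-t_i$ and $L=t_I$. For $i\ge2$,
\[
6\log i\le\Delta_i\le C\log i,\qquad t_i\asymp i\log i,\qquad L\sim\ell,\qquad I\asymp\ell/\log\ell .
\]

We first replace the time $N^2$ by a time that does not depend on what the walk does inside small discs. Let $j$ be a large integer, and draw the vertical lines with abscissa in $\lfloor N/j\rfloor\Z$. Let $\sigma$ be the first time at which the walk has either left $B(0,jN)$ or passed $\lfloor j^2/2\rfloor$ times from a line to a neighbouring one.

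A \emph{site} is a point $x\in s\Z^2$ with $|x|\le jN/2$ at distance at least $2r_j$ from the lines. There are at most $Cj^2/\varepsilon$ sites. From now on, good cells refer to the range of the walk at time $\sigma$. Let $q_j(N)$ be the probability that no site has a good cell.

\begin{lemma}\label{lem:time}
For $\rho$ large enough,
\[
\P\big(\tau_\rho>(1+j^{-1/2})N^2\big)-\delta_j\le q_j(N)\le\P\big(\tau_\rho>(1-3j^{-1/2})N^2\big)+\delta_j .
\]
\end{lemma}

\begin{proof}
The passage times between lines are i.i.d., with mean $2\lfloor N/j\rfloor^2$ and variance at most $C(N/j)^4$. So with probability $1-\delta_j$, we have $|\sigma-N^2|\le j^{-1/2}N^2$ and the first $2N^2$ steps have diameter at most $jN/4$. The first inequality follows.

For the second, translate the lines by an independent uniform element of $\{0,\dots,\lfloor N/j\rfloor-1\}$, and restart the walk when it first meets one of them. With probability $1-\delta_j$, the path of the restarted walk up to its time $\sigma$ contains the piece of $S$ between times $j^{-1/2}N^2$ and $(1-j^{-1/2})N^2$. If this piece covers a disc of radius $\rho$, choose one as a function of $S$. Its centre is within $3r_j$ of the translated lines with probability at most $Cjr_j/N=\delta_j$.
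\end{proof}

Let $x$ be a site and $j\le i\le I$. A \emph{crossing of level $i$} is a piece of the path from an entrance into $B(x,r_{i+1})$ to the next exit from $B(x,r_i)$. Let $T_i(x)$ be the number of successive crossings before $\sigma$, and $Y_i(x)=\sqrt{2\Delta_iT_i(x)}$.

Let $\calF_i(x)$ be generated by the pieces of path that remain when the crossings of level $i$ are removed. These $\sigma$-fields increase with $i$, and $T_i(x)$ is $\calF_i(x)$-measurable. Given $\calF_i(x)$, the crossings are independent walks conditioned on their exit points. We often drop $x$ from the notation.

We use a weak and a strong frontier:
\[
\calW_k=\{Y_i\le2t_i+\log^2i,\ k\le i<I\},\qquad\calS_k=\{Y_i\le2t_i-\log^2i,\ k\le i<I\}.
\]
For large $i$, the inequality $Y_i\le2t_i+\log^2i$ implies $T_i\le Ci^2\log i\le i^3$. We let $\calK(x)$ be the event that the cell of $x$ is good and $T_I(x)\le I^3$.

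\begin{lemma}\label{lem:frontier}
For every site $x$ and $j\le i\le I$, we have $\E e^{2Y_i(x)}\le i^Ce^{2t_i}$. Moreover,
\[
\P\big(\exists\text{ a site }x,\ \exists i\in[j,I]:\ Y_i(x)>2t_i+\log^2i\big)\le\delta_j .
\]
\end{lemma}

\begin{proof}
Let $d=r_{i+1}/i^2$ and $x'\in B(0,jN)$. Let $T'$ be the number of crossings from $B(x',r_{i+1}+d)$ to the complement of $B(x',r_i-d)$ before leaving $B(x',2jN)$. Then $T_i(x)\le T'$ for all sites with $|x-x'|\le d$.

By \eqref{eq:annulus}, each crossing is the last one with conditional probability at least $(\Delta_i-Ci^{-2})/(t_i+C\log i)$. Therefore
\[
\P\big(\sqrt{2\Delta_iT'}\ge y\big)\le C\exp\Big(-\frac{y^2}{2t_i+C\log i}\Big).
\]
This gives the first bound. For the second, take $y=2t_i+\log^2i$ and sum over a net of $i^Ce^{2t_i}$ points $x'$. The result is at most $\sum_{i\ge j}i^Ce^{-2\log^2i}$.
\end{proof}

The next lemma plays the role of the many-to-one formula. Let $I'\in\{I-5,I\}$ and $j\le k<I'$. Given $T_k$, we define a law $\P^*$ as follows.
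\begin{itemize}
\item $X$ is a Bessel process of dimension $0$ on $[t_{k+1},t_{I'}]$, whose initial value is drawn from the count $T_k$ of $[t_k,t_{k+1}]$.
\item For $k<i<I'$, $T_i$ is the count of $[t_i,t_{i+1}]$.
\item The range in $B(x,r_{I'+2})$ is that of $\calE^{B(x,r_{I'}),X_{t_{I'}}}$, and $T_{I'}$ is the number of its excursions that enter $B(x,r_{I'+1})$.
\end{itemize}

\begin{lemma}\label{lem:transfer}
Let $A$ be an event depending on $T_k,\dots,T_{I'}$ and on the range in $B(x,r_{I'+2})$, on which $T_i\le i^3$ for all $k\le i\le I'$. Then
\[
\P(A\,|\,\calF_k)=(1+O(1/k))\,\P^*(A\,|\,T_k).
\]
\end{lemma}

\begin{proof}
Let $q=\Delta_i/(\Delta_i+\Delta_{i+1})$, which is bounded away from $0$ and $1$. By \eqref{eq:annulus}, a walk started next to the circle of radius $r_{i+1}$ enters $B(x,r_{i+2})$ before leaving $B(x,r_i)$ with probability $q+O(1/\rho)$. By \eqref{eq:exit} and the Markov property at this entrance, it leaves $B(x,r_i)$ at $b$ without entering with probability
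\[
(1-q+O(i^{-6}))\,\P_x(\text{leave }B(x,r_i)\text{ at }b).
\]
Conditioning a crossing of level $i$ on its exit point thus changes the law of the crossings of level $i+1$ it contains by a factor $1+O(i^{-6})$. In particular, it contains $n$ of them with probability $(1-q)q^n(1+O(i^{-6}))^{n+1}$. So on the relevant values, the law of $T_{i+1}$ given $\calF_i$ is its law under $\P^*$ up to a factor $1+O(i^{-3})$. This also holds for $i+1=I'$, because the excursions that enter $B(x,r_{I'+1})$ have $\nu_{B(x,r_{I'})}$-mass $1/(\Delta_{I'}+O(1/\rho))$.

Now take $i=I'$. By \eqref{eq:entrance} and the Markov property at the exit time, the walk enters $B(x,r_{i+2})$ at $b$ before leaving $B(x,r_i)$ with probability $(q+O(\ell^{-5}))\mathrm{hm}_{r_{i+2}}(b-x)$. Hence, up to a factor $1+O(\ell^{-5})$, the law of the trace of a crossing on $B(x,r_{i+2})$ does not depend on its endpoints. An excursion that enters $B(x,r_{i+1})$ leaves a trace whose law is a mixture of these laws. As $T_{I'}\le\ell^3$, multiplying all the factors proves the lemma.
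\end{proof}

Take $I'=I$, $k\le I-2$ and $a=t_{k+1}$. We write $\Q_{v,y}$ for the law under which $b_t=2t-X_t$ is a Brownian bridge from $v$ at time $a$ to $y$ at time $L$. Under this law the counts are drawn from their conditional law given $X$, and are set to $0$ if $X$ is not positive at both ends of the interval. By the choice of $N$,
\begin{equation}\label{eq:yz}
2L-y=h_\rho-2m-z\quad\Longleftrightarrow\quad y=z+\log\ell+2\log u .
\end{equation}
For an event $A$ depending on $T_{k+1},\dots,T_{I-1}$, formula \eqref{eq:girsanov} thus becomes
\begin{equation}\label{eq:formula}
\P^*(A,\text{ the cell is good}\,|\,X_a)=u^4\varepsilon\,X_a^{1/2}e^{2X_a-2a}\int\frac{\ell^2\,e^{-(y-v)^2/(2(L-a))}}{\sqrt{2\pi m(L-a)(2L-y)}}\,\Q_{v,y}[\chi;A]\,\mu_\rho(dz),
\end{equation}
where $v=2a-X_a$. The factor $\ell^2$ will be cancelled by $L^{-3/2}$ from the frontier and $L^{-1/2}$ from the dimension.

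As $p$ is non-increasing, Lemma~\ref{lem:window} shows that $\mu_\rho$ has density at most $Ce^{-|z|/\sqrt m}$. The region $|z|>\ell^{1/5}$ therefore contributes $o(1)$ to the integral in \eqref{eq:formula}, and we ignore it from now on.

We call a level $i\in(k,I)$ \emph{regular} if
\[
|2t_i-Y_i-b_t|\le\log^2i\quad\text{and}\quad b_t\le t\qquad\text{for all }t\in[t_i,t_{i+1}].
\]
At a regular level, $Y_i\le2t_i+\log^2i$ implies $b\ge-f$ on $[t_i,t_{i+1}]$. We set $\hat y=y_++\log^5L$.

\begin{lemma}\label{lem:regular}
Assume $a\le L/4$ and $|y|\le\sqrt L$. If $k<i<I$ and $t_i\ge4|v|$, then
\begin{equation}\label{eq:irregular}
\Q_{v,y}\big(i\text{ is not regular},\ b\ge-f\text{ on }[t_{i+1},L]\big)\le Ce^{-c\log^3i}\,\hat y/L .
\end{equation}
Moreover, $\Q_{v,y}(\calW_{k+1})\le C(k+|v|)^C\,\hat y/L$.
\end{lemma}

\begin{proof}
By \eqref{eq:count} and Gaussian bounds on $b$, level $i$ is irregular with probability at most $Ce^{-c\log^3i}$. This proves \eqref{eq:irregular} when $t_{i+1}>L/4$. Otherwise we apply the Markov property at time $t_{i+1}$ and Lemma~\ref{lem:ballot}. The Cauchy--Schwarz inequality then absorbs the factor $(t_{i+1}+|b_{t_{i+1}}|)^3$.

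Let $i_0$ be the first level after $k$ with $t_{i_0}\ge4|v|$. If there is none, or if $t_{i_0}>L/4$, the second bound is trivial. Otherwise we decompose $\calW_{k+1}$ according to the last irregular level $i\ge i_0$ and use \eqref{eq:irregular}. If all these levels are regular, then $b\ge-f$ on $[t_{i_0},L]$, and Lemma~\ref{lem:ballot} applies at time $t_{i_0}$.
\end{proof}

\begin{lemma}\label{lem:first}
For every site and $j\le k\le I-2$,
\[
\P(\calW_k\cap\calK\,|\,\calF_k)\le k^Cu^4\varepsilon\,e^{2Y_k-2t_k}\qquad\text{and}\qquad\P(\calW_k\cap\calK)\le k^Cu^4\varepsilon .
\]
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:transfer} and \eqref{eq:formula} with $A=\calW_{k+1}$. If $a>L/4$, the integral is at most $C\ell^2\le k^C$. Otherwise, Lemmas~\ref{lem:regular} and~\ref{lem:window} bound it by
\[
C(k+|v|)^Cm^{-1/2}\int\hat y\,\mu_\rho(dz)+o(1)\le C(k+|v|)^C .
\]
We integrate over $X_a$, using the Cauchy--Schwarz inequality, \eqref{eq:chi}, and the bound $Y_k\le k^C$ valid on $\calW_k$. This gives the first inequality. The second follows from Lemma~\ref{lem:frontier}.
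\end{proof}

\begin{lemma}\label{lem:upper}
We have $\displaystyle\lim_{t\to0}\limsup_{\rho\to+\infty}\P\big(\tau_\rho\le t\rho^4\ell^{1/2}\big)=0$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:time}, \ref{lem:frontier} and~\ref{lem:first}, $\P(\tau_\rho\le N^2/2)\le\delta_j+j^Cu^4$ for $\rho$ large. We let $u\to0$, then $j\to+\infty$.
\end{proof}

\section{The lower bound and the limit law}\label{sec:lower}

We begin with a sharp version of the first moment estimate. It shows that the small scales act only through the number $\kappa_\rho$, and that the weak frontier can be replaced by the strong one.

\begin{lemma}\label{lem:sharp}
Let $k$ be large and fixed, and $I'=I$.
\begin{enumerate}
\item[(i)] There is a finitely supported function $\psi_k\ge0$, independent of $\rho$ and $u$, such that as $\rho\to+\infty$,
\[
\P^*(\calS_k\cap\calK\,|\,T_k)=u^4\varepsilon\kappa_\rho\big(\psi_k(T_k)+o(1)\big).
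\]
\item[(ii)] We have $\displaystyle\lim_{n\to+\infty}\limsup_{\rho\to+\infty}\max_{T_k}\varepsilon^{-1}\P^*\big((\calW_k\setminus\calS_n)\cap\calK\,\big|\,T_k\big)=0$.
\item[(iii)] We have $\displaystyle\liminf_{\rho\to+\infty}\varepsilon^{-1}\P^*(\calW_k\cap\calK\,|\,T_k=1)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only finitely many values of $T_k$ are compatible with $\calW_k$. Under $\P^*$, the event $\calW_k\cap\{T_I>I^3\}$ has probability at most $e^{-cI^3}=o(\varepsilon)$, so we may use \eqref{eq:formula}. By Lemma~\ref{lem:regular} and dominated convergence, we may fix $v$. The values $y\le\log^6L$ contribute $O(m^{-1/2}\log^6L)=o(1)$ to the integral. For the other values, the fraction in \eqref{eq:formula} is equivalent to $L/(2\sqrt{\pi m})$. It is thus enough to study
\[
\frac L{2y}\,\Q_{v,y}[\chi;A],\qquad\text{uniformly in }y\in[\log^6L,\sqrt L].
\]

We introduce two events.
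\begin{itemize}
\item $E_n$: we have $Y_i\le2t_i+\log^2i$ for $k<i<n$, and either $\calW_n$ holds or $b\ge0$ on $[t_n,L]$.
\item $A_n$: all levels $i\ge n$ are regular, and $b>f$ on $[t_n,L]$.
\end{itemize}
We claim that
\begin{equation}\label{eq:repulsion}
\limsup_{\rho\to+\infty}\ \sup_y\frac Ly\,\Q_{v,y}(E_n\setminus A_n)\le\delta_n .
\end{equation}
Let $n'=\lfloor n^{1/100}\rfloor$. On $E_n$, if $i$ is the last irregular level, then $b\ge-f$ on $[t_{i+1},L]$. By \eqref{eq:irregular}, the case $i\ge n'$ contributes $\delta_n$. In the remaining case $b\ge-f$ on $[t_{n'},L]$, and the failure of $A_n$ means $\zeta\ge t_n$. By Lemma~\ref{lem:ballot}, this contributes at most $Ct_{n'}^3t_n^{-1/3}=\delta_n$. This proves \eqref{eq:repulsion}. As $\calW_{k+1}\subset E_n$ and $A_n\subset\calS_n$, we obtain (ii).

For (i), define $\chi_n$ as $\chi$ with $[a,L]$ replaced by $[a,t_n]$, and let
\[
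F_n=\chi_n\ind{Y_i\le2t_i-\log^2i,\ k<i<n}.
\]
The variables $\chi\mathbf 1_{\calS_{k+1}}$ and $F_n\ind{b\ge0\text{ on }[t_n,L]}$ vanish outside $E_n$. They differ by at most $1/t_n$ on $E_n\cap A_n$, which is contained in $\calW_{k+1}$. By \eqref{eq:repulsion} and Lemma~\ref{lem:regular}, their means differ by at most $(\delta_n+o(1))y/L$. For fixed $n$,
\[
\frac L{2y}\Q_{v,y}\big[F_n;\ b\ge0\text{ on }[t_n,L]\big]=\frac L{2y}\Q_{v,y}\Big[F_n\big(1-e^{-2(b_{t_n})_+y/(L-t_n)}\big)\Big]\longrightarrow\Q\big[F_n(b_{t_n})_+\big],
\]
where under $\Q$ the process $b$ is a Brownian motion started from $v$. Consequently these limits form a Cauchy sequence in $n$, and $\frac L{2y}\Q_{v,y}[\chi;\calS_{k+1}]$ converges to its limit $\Psi_k(v)$. This proves (i), with
\[
\psi_k(T_k)=\ind{Y_k\le2t_k-\log^2k}\ \E^*\big[X_a^{1/2}e^{2X_a-2a}\,\Psi_k(2a-X_a)\,\big|\,T_k\big].
\]

For (iii), note that $v\in[1,2]$ with positive probability given $T_k=1$. For such $v$, we have $\Q_{v,y}(b\ge0)\sim2vy/L$. By \eqref{eq:irregular}, the probability that $b\ge0$ and some level is irregular is at most $\delta_ky/L$. If $b\ge0$ and all levels are regular, then $\calW_{k+1}$ holds and $\chi\ge e^{-1}$. Since $\kappa_\rho\ge c$, (iii) follows.
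\end{proof}

For $k>j$, we set
\[
J_x=\mathbf 1_{\calS_k(x)\cap\calK(x)},\qquad\lambda_x=\E[J_x\,|\,\calF_k(x)],\qquad\calN=\sum_xJ_x,\qquad\Lambda=\sum_x\lambda_x,
\]
where the sums run over sites. We write $x\sim x'$ if $|x-x'|\le3r_k$. If $x\not\sim x'$, then $J_{x'}$ and $\lambda_{x'}$ are $\calF_k(x)$-measurable, since they depend only on the crossings around $x'$.

In the rest of this section, constants may depend on $u_0$. By Lemma~\ref{lem:first},
\begin{equation}\label{eq:lambda}
\lambda_x\le k^C\varepsilon\,e^{2t_k-2\log^2k},\qquad\sum_{x'\sim x}\lambda_{x'}\le k^Ce^{-2\log^2k},\qquad\E[\calN]=\E[\Lambda]\le k^C .
\end{equation}

\begin{lemma}\label{lem:pairs}
We have $\displaystyle\limsup_{\rho\to+\infty}\sum_{x\ne x',\ x\sim x'}\E[J_xJ_{x'}]\le\delta_k$.
\end{lemma}

\begin{proof}
Suppose first that $3r_i<|x-x'|\le3r_{i-1}$ with $k<i\le I-2$. The event $\calW_i(x)\cap\calK(x)$ is then $\calF_i(x')$-measurable. On $\{J_{x'}=1\}$ we have $Y_i(x')\le2t_i-\log^2i$. Lemma~\ref{lem:first} gives
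\[
\E[J_xJ_{x'}]\le i^C\varepsilon\cdot i^C\varepsilon\,e^{2t_i-2\log^2i}.
\]
There are at most $i^C\varepsilon^{-2}e^{-2t_i}$ such pairs. Their total contribution is at most $\sum_{i>k}i^Ce^{-2\log^2i}=\delta_k$.

The remaining pairs satisfy $|x-x'|\le3r_{I-2}=3s\ell^{24}$, and there are at most $\ell^C/\varepsilon$ of them. We apply Lemma~\ref{lem:transfer} around $x$, from level $i=I-6$ to level $I'=I-5$. As in \eqref{eq:yz},
\[
\E[J_xJ_{x'}\,|\,\calF_i(x)]\le C\,\ind{Y_i\le2t_i-\log^2i}\ \E^*\big[p'(2t_{I'}-X_{t_{I'}}-\log\ell-2\log u)\,\big|\,T_i\big].
\]
Since $\log^2i\ge\frac12\log^2\ell$, the bounds \eqref{eq:twocells} and \eqref{eq:chi} show that this is at most $\ell^Ce^{-\log^{5/4}\ell}e^{2Y_i-4t_i}$. By Lemma~\ref{lem:frontier}, its mean is at most $\ell^Ce^{-\log^{5/4}\ell}\varepsilon$. These pairs therefore contribute $o(1)$.
\end{proof}

\begin{lemma}\label{lem:lower}
For $\rho$ large enough and all $t\ge0$, we have $\P(\tau_\rho>t\rho^4\ell^{1/2})\le Ce^{-ct}$.
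\end{lemma}

\begin{proof}
Take $u=1$ and fix $j$ large. In this proof, constants may depend on $j$. By Donsker's theorem, $\P(T_j(x)=1)\ge c$ for at least $c/\varepsilon$ sites. Lemmas~\ref{lem:transfer} and~\ref{lem:sharp}(iii) give $\sum_x\P(\calW_j\cap\calK)\ge c$. By Lemma~\ref{lem:sharp}(ii), we can fix $k$ such that $\E[\calN]\ge c$ for all large $\rho$.

If $x\not\sim x'$, then $\E[J_xJ_{x'}]=\E[\lambda_xJ_{x'}]\le C\varepsilon^2$ by \eqref{eq:lambda}. With Lemma~\ref{lem:pairs}, this gives $\E[\calN^2]\le C$. Hence
\[
\P(\tau_\rho\le\sigma)\ge\P(\calN\ge1)\ge\frac{\E[\calN]^2}{\E[\calN^2]}\ge c .
\]
As $\E[\sigma]\le N^2$, we get $\P(\tau_\rho\le CN^2)\ge c$. The centre of the disc is arbitrary, so the Markov property gives $\P(\tau_\rho>nn')\le\P(\tau_\rho>n)^{n'}$ for all integers $n,n'$. The lemma follows.
\end{proof}

The last step is a conditional version of the Chen--Stein method \cite{AGG89}.

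\begin{lemma}\label{lem:poisson}
There are random variables $Z_{j,k}\ge0$, whose laws depend only on $j$ and $k$, such that
\[
\limsup_{k\to+\infty}\ \limsup_{\rho\to+\infty}\ \sup_u\Big|q_j(N)-\E\big[e^{-u^4\kappa_\rho Z_{j,k}}\big]\Big|\le\delta_j .
\]
\end{lemma}

\begin{proof}
If $\calN\ge1$, some site has a good cell. Conversely, suppose that some site has a good cell and $\calN=0$. Then either the event of Lemma~\ref{lem:frontier} occurs, or $(\calW_j\setminus\calS_k)\cap\calK$ holds at some site. By Lemmas~\ref{lem:transfer} and~\ref{lem:sharp}(ii), we may therefore replace $q_j(N)$ by $\P(\calN=0)$.

For $w\in[0,1]$, let $\Phi(w)=\E[w^\calN e^{-w\Lambda}]$. Then $\Phi(0)=\P(\calN=0)$, $\Phi(1)=\E[e^{-\Lambda}]$, and
\[
\Phi'(w)=\sum_x\E\big[(J_xw^{\calN-1}-\lambda_xw^\calN)e^{-w\Lambda}\big].
\]
Let $\calN^x$ and $\Lambda^x$ be the sums restricted to $x'\not\sim x$. They are $\calF_k(x)$-measurable, so
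\[
\E\big[(J_x-\lambda_x)w^{\calN^x}e^{-w\Lambda^x}\big]=0 .
\]
Subtracting this identity from each term of $\Phi'$, we obtain
\[
|\Phi'(w)|\le\sum_{x\sim x'}\E\big[J_xJ_{x'}\ind{x\ne x'}+2J_x\lambda_{x'}+\lambda_x\lambda_{x'}\big].
\]
By \eqref{eq:lambda} and Lemma~\ref{lem:pairs}, $\limsup_\rho|\P(\calN=0)-\E[e^{-\Lambda}]|\le\delta_k$.

By Lemmas~\ref{lem:transfer} and~\ref{lem:sharp}(i),
\[
\Lambda=(1+O(1/k))\,u^4\kappa_\rho\Big(\varepsilon\sum_x\psi_k(T_k(x))+o(1)\Big).
\]
After dividing space by $N$, the lines and the radii $r_j,r_k,r_{k+1}$ converge, and the mesh $s/N$ of the sites tends to $0$. For each centre $x$, the number $T_k^{\mathrm{BM}}(x)$ of crossings made by the limiting stopped Brownian path is almost surely locally constant in the path and the centre. As $\psi_k$ is bounded, Donsker's theorem and dominated convergence show that $\varepsilon\sum_x\psi_k(T_k(x))$ converges in law to
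\[
Z_{j,k}=\int\psi_k\big(T_k^{\mathrm{BM}}(x)\big)\,dx .
\]
The integral is over the $x\in\R^2$ with $|x|\le j/2$ at distance at least $2(j!)^{-6}$ from $j^{-1}\Z\times\R$. Finally, multiplying $\Lambda$ by $1+O(1/k)$ changes $e^{-\Lambda}$ by $O(1/k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\beta_\rho=\rho^4\ell^{1/2}\kappa_\rho^{-1/2}$ and $F_\rho(t)=\P(\tau_\rho>t\beta_\rho)$. By Lemma~\ref{lem:window}, $\beta_\rho\asymp\rho^4\ell^{1/2}$. The choice $N^2=t\beta_\rho$ corresponds to $u^4\kappa_\rho=t^2$.

The functions $t\mapsto\E[e^{-t^2Z_{j,k}}]$ are uniformly Lipschitz in $\log t$. So by Lemmas~\ref{lem:time} and~\ref{lem:poisson}, for every $n\ge1$ we can choose $j$, then $k$, such that $Z^{(n)}=Z_{j,k}$ satisfies
\[
\limsup_{\rho\to+\infty}\Big|F_\rho(t)-\E\big[e^{-t^2Z^{(n)}}\big]\Big|\le\frac1n\qquad\text{for all }t\in[1/n,n].
\]
It follows that $F_\rho(t)$ as $\rho\to+\infty$, and $\E[e^{-t^2Z^{(n)}}]$ as $n\to+\infty$, converge to the same limit $F(t)$.

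By Lemma~\ref{lem:upper}, $F(0+)=1$. The continuity theorem for Laplace transforms then gives $F(t)=\E[e^{-t^2Z'}]$ for a finite random variable $Z'\ge0$. By Lemma~\ref{lem:lower}, $F(t)\to0$ as $t\to+\infty$, so $Z'>0$ almost surely.

Lemma~\ref{lem:lower} also shows that $\tau_\rho/\beta_\rho$ is uniformly integrable. Hence $\E[\tau_\rho]/\beta_\rho\to\gamma=\int_0^{+\infty}F(t)\,dt\in(0,+\infty)$. This proves the bounds on $\E[\tau_\rho]$, which extend to all $\rho\ge2$ by monotonicity. It also proves \eqref{eq:main}, with $Z=\gamma^2Z'$.

Finally, fix $y\in\R$ and let $\rho=e^yn^{1/4}(\log n)^{-1/8}$. Then $\rho^4\ell^{1/2}\sim e^{4y}n/2$ and $\{\rho_n^*\ge\rho\}=\{\tau_\rho\le n\}$. By Lemmas~\ref{lem:upper} and~\ref{lem:lower},
\[
\lim_{y\to+\infty}\limsup_{n\to+\infty}\P(\rho_n^*\ge\rho)=0\qquad\text{and}\qquad\lim_{y\to-\infty}\limsup_{n\to+\infty}\P(\rho_n^*<\rho)=0,
\]
which is the first assertion of the theorem.
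\end{proof}

\end{document}
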